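# An effective Segal conjecture for the norm of $\mathbb F_p$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend the Hahn–Wilson descent method from $C_2$ to all finite $p$-groups. For an elementary abelian group, we identify the localized descent algebroid with a formal neighbourhood of the diagonal, and we compute the limiting $E_2$-page with explicit estimates. For every finite $p$-group $G$, we deduce a bound on divisibility by the Euler class in the $RO(G)$-graded homotopy of $N_e^G\mathbb F_p$. The bound is optimal up to logarithmic factors and strengthens the Segal conjecture. The proof assumes no case of that conjecture.

## 1. Introduction

Let $k=\mathbb F_p$, also regarded as a spectrum, and let $G$ be a nontrivial finite $p$-group. Write $\mathbf N_G=N_e^Gk$ for the Hill–Hopkins–Ravenel norm, and $N=k^{\otimes G}$ for its underlying spectrum with $G$-action. Let $\gamma$ be the reduced complex regular representation, $|\gamma|$ its real dimension, and $a\colon S^0\to S^\gamma$ its Euler class.

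### Previous results

Hahn and Wilson [HW] computed the $E_2$-page of the descent spectral sequence of $N\to k$ for $G=C_2$, and deduced Lin's theorem. They asked whether the method extends to elementary abelian groups. Angelini-Knoll and Zou [AKZ] treated $C_p$ for odd $p$. Nikolaus [N1] gave a short proof for $C_p$, identifying a related descent complex with a completed Amitsur complex. For $C_2$, further computations appear in [MSZ].

For general $G$, Carlsson [Ca] proved the Segal conjecture using the Ext calculation of Adams–Gunawardena–Miller [AGM]. Building on both, Bergsaker and Rognes [BR] proved it for norms of bounded below spectra of finite type. The strongest form known is that $(N_e^GX)^\wedge_p$ is Borel complete for every bounded below $X$. This is proved by Nikolaus [N2], who reports independent proofs by Subramanian and Yang. By the formal reductions in [N2, §§3–4], it is equivalent to
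$$\lim_m\,(S^{-m\gamma}\otimes \mathbf N_G)^G=0\quad\text{for all }G. \tag{1}$$

Statement (1) says that no nonzero homotopy class of $\mathbf N_G$ is infinitely divisible by $a$. The results for general $G$ give no bound on this divisibility. Nikolaus takes (1) from [BR], and leaves open the problem of proving it by descent.

### New results

Fix a norm $|\cdot|$ on $RO(G)\otimes\mathbb R$.

**Theorem A.** *Let $r$ be the minimal number of generators of $G$.*

1. *There is a constant $C$ such that, for every $\alpha\in RO(G)$, the map*
$$a^j\colon \pi^G_{\alpha+j\gamma}\mathbf N_G\longrightarrow\pi^G_\alpha \mathbf N_G$$
*is zero whenever $j\ge C\,D(\log D)^r$, where $D=2+|\alpha|$.*
2. *For every $i\geq 0$, some nonzero element of $\pi^G_{2p^i-1}\mathbf N_G$ is divisible by $a^{p^i-1}$.*

Thus the bound is optimal up to its logarithmic factor, even in integer degrees. I do not know whether that factor is necessary.

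Theorem A rests on a higher-rank version of the Hahn–Wilson calculation. Let $A^s=k^{\otimes_N(s+1)}$ be the descent complex, with units $\eta_0,\dots,\eta_s\colon k\to A^s$. For a spectrum $E$ with $G$-action put
$$W_mE=(S^{-m\gamma}\otimes E)_{hG},\qquad E^{\rm loc}=\operatorname{colim}_j\,(S^{j\gamma}\otimes E)^{hG}.$$
For $G=V=(C_p)^r$, let $S=H^*(V;k)$, let $L\in S$ be the Euler class of $\gamma$, and put
$$R=S[L^{-1}],\qquad B^s=\lim_w\pi_*(\tau_{\le 2w}A^s)^{\rm loc}.$$
Limits and completions of graded rings are taken degreewise.

**Theorem B.** *The units identify the cosimplicial ring $B^\bullet$ with the completion of $R^{\otimes_k(\bullet+1)}$ at the kernel $J$ of multiplication to $R$.*

**Theorem C.** *For $G=V$ and $m\ge0$, consider the descent spectral sequence*
$$E_2^{s,t}(m)=H^s(\pi_tW_mA^\bullet)\Longrightarrow \pi_{t-s}W_mN.$$
*There is a constant $C$ such that, for $m'\ge C(1+|t|+m)$, the map $E_2^{s,t}(m')\to E_2^{s,t}(m)$ is zero unless $(s,t)=(0,-r)$. In that bidegree its image is spanned by $p^{\binom r2}$ explicit iterated residues. These form a basis of $\lim_mE_2^{*,*}(m)$.*

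For $V=C_2$, these two statements recover the Hopf algebroid and the $E_2$-page of [HW] with the Euler class inverted. We do not determine the individual groups $E_2^{s,t}(m)$.

Theorem A implies (1), so it also answers the questions of Hahn–Wilson and Nikolaus. The dimension $p^{\binom r2}$ is that of the Steinberg module, as expected from [AGM]. The isotropy separation in §6 follows Carlsson's strategy [Ca, CMP, BR].

In §§2–5 we take $G=V$. All constants depend only on the group.

## 2. Residues

We grade $S$ homologically. It is $k[y_1,\dots,y_r]$ if $p=2$, and $k[y_1,\dots,y_r]\otimes\Lambda(x_1,\dots,x_r)$ if $p$ is odd. We call these generators the *variables*. When $p=2$, read $x_i=1$ in the formulas of this section.

The class $L$ is a product of nonzero linear forms in the $y_i$, and every such form divides it. Put $P=k[y_1,\dots,y_r][L^{-1}]$.

The Thom isomorphism identifies $H^*(W_m\mathbb S)$ with $L^{-m}S\subset R$, for all $m\in\mathbb Z$. Thus $\pi_*W_mk$ is the graded dual of $L^{-m}S$, and the maps $\pi_*W_{m+1}k\to\pi_*W_mk$ are onto.

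Define $\operatorname{res}\colon P\to k$ by expanding in $k((y_1^{-1}))\cdots((y_r^{-1}))$ and taking the coefficient of $(y_1\cdots y_r)^{-1}$. Extend it to $R$ by first taking the coefficient of $x_1\cdots x_r$. Every ordered basis of linear forms gives such an *iterated residue*.

**Lemma 1.** *Up to a unit, every iterated residue is the Hurewicz image of an element of $\lim_m\pi_{-r}W_m\mathbb S$ that maps to zero in each $\pi_{-r}(S^{-m\gamma})^V$.*

*Proof.* Call the basis $y_1,\dots,y_r$. Let $H$ be the subgroup of order $p$ on which $y_1,\dots,y_{r-1}$ vanish, and let $S',R'$ be the rings attached to $V/H$. A genuine $V$-spectrum $E$ has a natural cofibre sequence
$$E_{hV}\to (E^H)_{h(V/H)}\to(\Phi^HE)_{h(V/H)}\xrightarrow{\ \Delta\ }\Sigma E_{hV}.$$
The map $E_{hV}\to E^V$ factors through the second term, so it kills the image of $\Delta$.

Take $E=S^{-\beta}$, with $\beta$ a sum of nontrivial complex characters. Passing to cohomology and to the colimit over $\beta$ gives $\Delta^*\colon R\to R'$. This map is $S'$-linear, hence $R'$-linear. We claim that, up to a unit, it takes the coefficient of $x_r/y_r$ in the expansion at $y_r=\infty$.

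For $\beta=0$ the unit splits the sequence, so $\Delta^*$ vanishes on $S$.

Next let $\beta=j\chi$ with $j\ge1$, where the character $\chi$ corresponds to a form $y_\chi\in y_r+\langle y_1,\dots,y_{r-1}\rangle$. Let $x_\chi$ be the matching exterior class. Since $V=\ker\chi\times H$, the map $\Delta$ is the smash product of $B(\ker\chi)_+$ with a map $S^0\to\Sigma(S^{-j\chi})_{hH}$. The latter depends only on $j$ and $\chi|_H$. Its Hurewicz image is the boundary of $1\in\pi_0(S^{-j\chi}\otimes k)^{tH}$, which is nonzero because $\pi_0(S^{-j\chi}\otimes k)^{hH}=0$.

So $\Delta^*(x_\chi/y_\chi)$ is a nonzero constant independent of $\chi$. For degree reasons, $\Delta^*$ kills all other Laurent monomials in $x_\chi,y_\chi$. By partial fractions, these monomials and $S$ span $R$ over $R'$. This proves the claim.

Now start with $1\in\pi_0\mathbb S$ for the trivial group and apply $\Delta$ successively $r$ times, using $E=S^{-m\gamma}$ at each stage. ∎

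Let $\phi$ be such a class for $\operatorname{res}$. Cap product with $\phi$ gives maps
$$\cap\,\phi\colon \pi_{t+r}E^{\rm loc}\to\pi_tW_mE,$$
compatible in $m$ and natural in the spectrum $E$ with $V$-action.

The pairing $\operatorname{res}(fg)$ on $R$ is nondegenerate, since multiplication by a Laurent monomial extracts any chosen coefficient. Put
$$R_m=\{f\in R:\operatorname{res}(fL^{-m}S)=0\}.$$
As $L^{-m}S$ is finite-dimensional in each degree, we have
$$\cap\,\phi\colon R/R_m\xrightarrow{\ \cong\ }\pi_{*-r}W_mk,\qquad L^jR_m=R_{m+j},\qquad R_m^\perp=L^{-m}S. \tag{2}$$

For each of the $p^{\binom r2}$ lower unitriangular matrices $u$, put $\ell^u_i=\sum_j u_{ij}y_j$. Let $\operatorname{res}_u$ be the residue for the reversed basis $(\ell_r^u,\dots,\ell_1^u)$, and let $\phi_u$ be a class realizing it as in Lemma 1.

**Lemma 2.** *The functionals $\operatorname{res}_u$ are linearly independent. There is a constant $C_0\geq 2$ with the following property. If $m\ge1$, if $q\ge C_0m$ is a power of $p$, and if $g\in P$ has degree zero, then $g^q\cap\phi\in\pi_{-r}W_mk$ is a linear combination of the $\phi_u$.*

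*Proof.* Put $\omega_v=(\ell_1^v\cdots\ell_r^v)^{-1}$. Taking residues one at a time shows that $\operatorname{res}_u(\omega_v)\ne0$ exactly when every subspace $\langle\ell^u_i,\dots,\ell^u_r\rangle$ is spanned by some of the $\ell_j^v$.

This subspace is complementary to $\langle y_1,\dots,y_{i-1}\rangle$, so it must then be $\langle\ell^v_i,\dots,\ell^v_r\rangle$. Intersecting with $\langle y_1,\dots,y_i\rangle$ gives $u=v$. Hence the $\operatorname{res}_u$ restrict to a basis of the dual of $\Omega=\operatorname{span}\{\omega_v\}$.

Let $\kappa\colon P\to P$ be the Cartier operator on forms $f\,dy_1\cdots dy_r$. It is additive and satisfies $\kappa(g^pf)=g\kappa(f)$. It sends $\prod y_i^{n_i-1}$ to $\prod y_i^{n_i/p-1}$ if $p$ divides all $n_i$, and to zero otherwise. It is unchanged by linear changes of coordinates over $k$. In particular, it preserves all iterated residues.

By iterated partial fractions, $P$ is spanned by Laurent monomials in the bases $\ell^v$. Each such monomial is either some $\omega_v$, which $\kappa$ fixes, or is killed by a power of $\kappa$. So some $\kappa^{e_0}$ carries the part of $L^{-1}k[y]$ of polynomial degree $-r$, which is finite-dimensional, into $\Omega$.

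Moreover, $\kappa$ preserves polynomial degree $-r$, and $\kappa^e(L^{-m}k[y])\subset L^{-1}k[y]$ when $p^e\ge m$. Take $C_0=p^{e_0+1}$ and write $q=p^e$. For $f\in L^{-m}k[y]$ of polynomial degree $-r$, we then have $\kappa^ef\in\Omega$. Write $\operatorname{res}(g\,\cdot)=\sum c_u\operatorname{res}_u$ on $\Omega$. Then
$$\operatorname{res}(g^qf)=\operatorname{res}(g\,\kappa^ef)=\sum c_u\operatorname{res}_u(\kappa^ef)=\sum c_u\operatorname{res}_u(f).\qquad∎$$

## 3. The descent algebroid

### A resolution by permutation modules

Write $k^{\otimes\Gamma}$ for the tensor of the $\mathbb E_\infty$-ring $k$ with a space $\Gamma$. Bökstedt's theorem [Bö] says that $\pi_*k^{\otimes S^1}$ is polynomial on a class of degree $2$. For finite connected graphs, which are wedges of circles, it gives a natural isomorphism
$$\pi_*k^{\otimes\Gamma}=\operatorname{Sym}H_1(\Gamma;k).$$
Here $\operatorname{Sym}^w$ lies in degree $2w$, and we call $w$ the *weight*.

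Let $[s]=\{0,\dots,s\}$, and let $*$ denote the join of discrete sets. Then $A^s=k^{\otimes([s]*V)}$. Define
$$A^{s,n}=k^{\otimes([s]*(V\sqcup[n]))},\qquad U^{s,n}=k^{\otimes([s]*[n])}.$$
There is an equivariant bicosimplicial map $U\to A$, with trivial action on $U$. The object $U^{s,\bullet}$ is the descent complex of $k^{\otimes(s+1)}\to k$. That map has $1$-connective fibre, so $\operatorname{Tot}U^{s,\bullet}=k^{\otimes(s+1)}$. Likewise $\operatorname{Tot}A^\bullet=N$. For fixed $s$, all module structures below are taken through $\eta_0$.

For a nonempty finite set $I$, the ring $\pi_*k^{\otimes([s]*I)}$ is the $s$-th tensor power of the ring of translation-invariant polynomials in variables $v_i$, $i\in I$. Thus $\pi_*A^{s,\bullet}$ is the standard complex computing
$$H^*\bigl(\mathbb G_a^s;\,k[v_g:g\in V]^{\otimes s}\bigr),$$
and $\pi_*U^{s,\bullet}$ computes $H^*(\mathbb G_a^s;k)$. The module $k[v_g:g\in V]$ is the tensor product of its invariants with the regular representation. So $\pi_*A^{s,\bullet}$ is a resolution of $\pi_*A^s$.

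Let $C^n_w$ be the normalized cochains of weight $w$ in this resolution. A basis consists of the monomials in the $s$ copies of $v_g-v_0$ and $v_i-v_{i-1}$ in which every index $i=1,\dots,n$ occurs. Hence $C_w^n$ is a finite permutation $V$-module, and it vanishes for $n>w$.

Define a bifiltration, functorial in $[s]$, by
$$F^{w,n}A^s=\operatorname{fib}\bigl(\operatorname{Tot}\tau_{\ge2w}A^{s,\bullet}\to\operatorname{Tot}_{n-1}\tau_{\ge2w}A^{s,\bullet}\bigr),\qquad w,n\ge0,$$
with $\operatorname{Tot}_{-1}=0$. Its terms are connective, $F^{w,0}A^s=\tau_{\ge2w}A^s$, and its bigraded pieces are $\Sigma^{2w-n}C^n_w$. The same formula applied to $U$ bifilters $k^{\otimes(s+1)}$.

### Generators

We use the following classical calculation [Ja, Part I, Chapter 4].

- If $p=2$, then $H^*(\mathbb G_a;k)$ is polynomial on classes of bidegree $(w,n)=(2^i,1)$, $i\ge0$.
- If $p$ is odd, it is exterior on classes of bidegree $(p^i,1)$, $i\ge0$, tensored with a polynomial ring on classes of bidegree $(p^i,2)$, $i\ge1$.
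- The first $r$ generators of each family generate a subalgebra that restricts isomorphically to the cohomology of the Frobenius kernel $\alpha_{p^r}$.

The class of bidegree $(p^i,1)$ is represented by $(v_1-v_0)^{p^i}$.

The weight filtration gives a multiplicative spectral sequence $H^n(\mathbb G_a;k)_w\Rightarrow\pi_{2w-n}(k\otimes k)$. By Milnor's calculation [Mi], the two sides have the same finite dimension in each degree, so it collapses. In the degree of a generator, that generator spans the term of lowest weight, and all other terms are decomposable. Milnor's generators are therefore detected, up to units, by the generators above. Their bidegrees are
$$\xi_i:(2^{i-1},1)\quad(p=2),\qquad\qquad \tau_i:(p^i,1),\quad\xi_i:(p^i,2)\quad(p\text{ odd}).$$

Let $\Xi$ consist of $\xi_1,\dots,\xi_r$, together with $\tau_0,\dots,\tau_{r-1}$ if $p$ is odd. For $\zeta\in\Xi$ and $1\le j\le s$, let $\zeta^{(j)}$ be the image of $\zeta$ under $\{0,j\}\subset[s]$. From now on $\theta$ ranges over the monomials in the $\zeta^{(j)}$ that are square-free in the exterior generators. Write $(w(\theta),n(\theta))$ for the sum of the bidegrees of the factors.

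A monomial $\theta$ of bidegree $(w,n)$ lifts to $\pi_{2w-n}F^{w,0}k^{\otimes(s+1)}$ by multiplicativity. It lifts further to $F^{w,n}$, because $\operatorname{Tot}_{n-1}\tau_{\ge2w}U^{s,\bullet}$ is $(2w-n+1)$-connective.

Let $E\langle w,n\rangle$ be the bifiltered object that is $E$ in indices at most $(w,n)$, and zero elsewhere. The lifts define a cofibre sequence of bifiltered $k$-modules with $V$-action:
$$Y^s=\bigoplus_\theta\Sigma^{|\theta|}k\langle w(\theta),n(\theta)\rangle\longrightarrow A^s\longrightarrow X^s. \tag{3}$$

**Lemma 3.** *For each $w$, the $n$-filtered object $\Sigma^{-2w}\operatorname{gr}^wX^s$ is a bounded cochain complex, filtered by degree. It is a direct sum of complexes $k\xrightarrow{=}k$ and a complex whose terms are sums of modules $k[V/H]$ with $H\ne V$.*

*Proof.* The Brauer quotient of a $V$-module $M$ is
$$\operatorname{Br}M=M^V\Big/\sum_{H<V}\operatorname{tr}_H^VM^H.$$
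For a permutation module, it has the fixed basis elements as a basis.

Put $\nu=\prod_gv_g$. The only $V$-fixed subsets of $V$ are $\emptyset$ and $V$, so $\prod_g(v_g+b)=\nu+b^{p^r}$ in the Brauer quotient. Thus $\operatorname{Br}C$ is the normalized complex for $\mathbb G_a^s$ with coefficients in
$$k[\nu]^{\otimes s}=k[\mathbb G_a/\alpha_{p^r}]^{\otimes s}.$$
By Shapiro's lemma its cohomology is $H^*(\alpha_{p^r}^s;k)$, and the map from trivial coefficients is restriction. The cocycles $\bar\theta\in C$ representing the monomials $\theta$ therefore give a basis of $H^*(\operatorname{Br}C)$.

These cocycles come from $U$, so in each degree they lie in a trivial direct summand. It follows that $\bar C=C/\langle\bar\theta\rangle$ is a complex of permutation modules with acyclic Brauer quotient. Its part of weight $w$ is $\Sigma^{-2w}\operatorname{gr}^wX^s$.

If $\operatorname{Br}\bar C_w\neq0$, acyclicity forces some differential to have a nonzero matrix entry between two trivial summands. Gaussian elimination splits off $k\xrightarrow{=}k$. The complement is again a permutation complex with acyclic Brauer quotient. Repeat until no trivial summands remain. ∎

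### Proof of Theorem B

The functor $(-)^{\rm loc}$ is exact and lax symmetric monoidal. It kills $k[V/H]$ for $H\neq V$, since $\gamma^H\ne0$. By Lemma 3, $\pi_*(\tau_{\le2w}A^s)^{\rm loc}$ is free over $R$ on the $\theta$ with $w(\theta)\le w$. Hence
$$B^s=\prod_\theta R\,\theta=R[[\zeta^{(j)}:\zeta\in\Xi,\ 1\le j\le s]], \tag{4}$$
a graded-commutative power series ring.

For a variable $z$, put $\delta_jz=\eta_jz-\eta_0z$. The $J$-adic completion of $R^{\otimes(s+1)}$ is the power series ring over $R$ on the $\delta_jz$. It therefore suffices to show that the linear parts of the $\delta_1z$, expanded in the generators $\Xi$, form an invertible matrix.

Milnor's formulas give
$$\delta_1y_l=\sum_{i\ge1}y_l^{p^i}\xi_i,\qquad \delta_1x_l=\sum_{i\ge0}y_l^{p^i}\tau_i\quad(p\text{ odd}).$$
A Milnor generator of weight $w$ maps to a series involving only monomials of weight at least $w$. Thus generators outside $\Xi$ have no linear part, except that $\tau_r$ may contribute a multiple of $\xi_r$.

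The matrix is therefore block triangular. Its diagonal blocks are $(y_l^{p^i})_{1\le i\le r}$ and, for odd $p$, $(y_l^{p^i})_{0\le i<r}$. Their determinants are Moore determinants, which are products of nonzero linear forms and hence units in $R$. ∎

## 4. A uniform bound on torsion

Localization discards torsion, and we need to bound that torsion independently of $s$ and $w$. We do so by combining the index $m$ with the two filtrations.

Fix an integer $c\ge3$, and put $\|\theta\|=c\,w(\theta)+2n(\theta)$. For a bifiltered spectrum $F$ with $V$-action, form the total filtration
$$Z_\mu F=\operatorname*{colim}_{m+cw+2n\,\ge\,\mu}W_m(F^{w,n}),\qquad \mu\in\mathbb Z.$$
Here $m\in\mathbb Z$ and $w,n\geq 0$, and arrows lower the indices. This functor preserves colimits, receives a natural map from $W_\mu F^{0,0}$, and satisfies
$$Z_\mu(E\langle w,n\rangle)=W_{\mu-cw-2n}E.$$
The terms with $m\le\mu$ are cofinal. So if all $F^{w,n}$ are connective, then for fixed $t$ we have $\pi_tZ_\mu F=0$ for $\mu\ll0$.

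**Lemma 4.** *The map $\pi_*Z_{\mu+2}X^s\to\pi_*Z_\mu X^s$ is zero for all $s$ and $\mu$.*

*Proof.* Consider the spectral sequence of this tower, in which $d_j$ raises $\mu$ by $j$. It suffices to prove that $E_3=0$. Indeed, the derived exact couple then shows that the images in question map isomorphically to one another as $\mu$ decreases, and they vanish for $\mu\ll0$.

A step in $w$ has total filtration $c\geq3$. So replacing $X^s$ by its associated graded in the $w$-direction does not change $E_3$. In detail, regard filtered objects as graded modules over $\mathbb S[\varpi]$. The total filtration is base change along
$$(\varpi_m,\varpi_w,\varpi_n)\mapsto(\varpi,\varpi^c,\varpi^2).$$
Its reduction modulo $\varpi^3$ determines $E_3$, and depends only on the reduction modulo $\varpi_w$. In the same way, passing to the associated graded in the $n$-direction does not change $E_2$.

We can therefore treat the summands in Lemma 3 separately.

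For $H\ne V$, the transition maps of $W_m(k[V/H])$ are null. So a complex built from these modules has $E_2=0$.

A summand $k\xrightarrow{=}k$ gives, up to shifts, the tower of cofibres of $W_mk\to W_{m-2}k$. These maps are onto on homotopy, so the homotopy groups of the cofibres are their kernels. Two transitions kill these kernels, and hence $E_3=0$. ∎

For fixed $t$ and $\mu$, we have $\pi_tW_\mu A^s=\pi_tW_\mu\tau_{\le2w}A^s$ when $w$ is large. So cap product with $\phi$ defines cosimplicial maps, compatible in $\mu$:
$$\Psi_\mu\colon B^\bullet\to\pi_{*-r}W_\mu A^\bullet\to\pi_{*-r}Z_\mu A^\bullet.$$
Define a closed subgroup and a closed subring of $B^s$ by
$$K_\mu=\prod_\theta R_{\mu-\|\theta\|}\,\theta,\qquad \mathcal O=\prod_\theta L^{-\|\theta\|}S\,\theta.$$
By (2), $R_\mu\mathcal O\subset K_\mu$.

**Proposition 5.** *We have $K_\mu\subset\ker\Psi_\mu\subset K_{\mu-2}$. The image of $\pi_*Z_{\mu+2}A^s\to\pi_*Z_\mu A^s$ lies in the image of $\Psi_\mu$.*

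*Proof.* By (2), cap product identifies $B^s/K_\mu$ with $\pi_{*-r}Z_\mu Y^s$; only finitely many $\theta$ contribute in each degree. By naturality of cap product, $\Psi_\mu$ is this identification followed by the map induced by $Y^s\to A^s$. Now apply Lemma 4 to the long exact sequences of (3). ∎

We also need a map back to the original tower. The bifiltration obtained from $\tau_{\le2w}A^{s,\bullet}$ vanishes when either index exceeds $w$. It therefore maps naturally to $(\tau_{\le2w}A^s)\langle w,w\rangle$. This factors the canonical cosimplicial map as
$$W_\mu A^\bullet\to Z_\mu A^\bullet\to W_m\tau_{\le2w}A^\bullet,\qquad \mu\ge m+(c+2)w. \tag{5}$$

## 5. Contracting homotopies

### Estimates

**Lemma 6.** *There is an integer $e\ge0$, independent of $c$, such that each $\zeta\in\Xi$ is a power series over $S$, without constant term, in the elements $\delta_1z/L^e$. If $c=e+7$, then every $\delta_jz/L^e$ lies in $\mathcal O$.*

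*Proof.* Write $\eta_1z=\sum f_\theta\theta$, and apply Proposition 5 with $c=3$.

The class $\eta_1z\in\pi_*(A^1)^{hV}$ defines an equivariant $k$-linear map $\Sigma^{|z|}k\to A^1$. By naturality, $\Psi_2(f\,\eta_1z)=0$ for all $f\in R_2$. Hence $R_2f_\theta\subset R_{-\|\theta\|}$, and (2) gives $f_\theta\in L^{-2-\|\theta\|}S$. Since $n(\theta)\le w(\theta)$, we obtain
$$f_\theta\in L^{-7w(\theta)}S\qquad(\theta\ne1).$$
This estimate does not involve $c$. It proves the second assertion for any $e\geq 0$.

Let $M$ be the invertible matrix of linear terms from the proof of Theorem B. Substitute $\zeta=L^{e'}\zeta'$. The weight of a monomial is at most $p^r$ times its length. So for large $e'$, the estimate gives, in vector notation,
$$L^{-e'}M^{-1}(\delta_1z)=\zeta'+(\text{terms of length}\ge2\text{ in }\zeta'\text{ with coefficients in }S).$$
Invert this system over $S$, and choose $e$ so that $L^{e-e'}M^{-1}$ has entries in $S$. ∎

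**From now on fix $c=e+7$.**

Let $q>1$ be a power of $p$. Put $T=k[\lambda_z]/(\lambda_z^q-1)$, with one generator of degree zero for each variable $z$. Then $\varepsilon_z=\lambda_z-1$ satisfies $\varepsilon_z^q=0$. The rule $z\mapsto\lambda_zz$ fixes $L^q$, so it defines a ring map $\sigma\colon R\to R\otimes T$.

For $0\le i\le s$, define ring maps $h_i\colon B^{s+1}\to B^s\otimes T$ by
$$h_i\eta_j=\eta_j\quad(j\le i),\qquad h_i\eta_j=\eta_{j-1}\sigma\quad(j>i).$$
These exist and are continuous by Theorem B, because the $\varepsilon_z$ are nilpotent. They are $R$-linear through $\eta_0$.

**Lemma 7.** *There is an integer $C_1$, independent of $s,i,\mu,q$, such that $h_i(K_{\mu+C_1q})\subset K_\mu\otimes T$.*

*Proof.* Put $e_1=e+\max_{\zeta\in\Xi}\|\zeta\|$, and consider the closed subring
$$\mathcal O'=\mathcal O[\varepsilon_z/L^{e_1}]\subset B^s\otimes T.$$
For $j\le i$ we have $h_i\zeta^{(j)}=\zeta^{(j)}$. For $j>i$ we have
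$$h_i(\delta_jz)=\delta_{j-1}z+\varepsilon_z\eta_{j-1}z,$$
and $\eta_{j-1}z\in\mathcal O$. Substituting in the power series of Lemma 6 gives
$$h_i\zeta^{(j)}\in\zeta^{(j-1)}+L^{e_1-e}\mathcal O',$$
where $\zeta^{(0)}=0$.

In both cases $h_i\zeta^{(j)}\in L^{\|\zeta\|}\mathcal O'$. Hence $h_i\theta\in L^{\|\theta\|}\mathcal O'$ for all $\theta$, and so $h_i(R_{\mu-\|\theta\|}\theta)\subset R_\mu\mathcal O'$ for every $\mu$. There are at most $2r$ variables, so $\mathcal O'\subset L^{-2re_1q}\mathcal O\otimes T$. Take $C_1=2re_1$ and use continuity. ∎

### The $E_2$-page

Put $\widetilde E^{s,t}(\mu)=H^s(\pi_tZ_\mu A^\bullet)$, and let $v_p$ be the $p$-adic valuation. Part 1 below is the higher-rank counterpart of the Euler-torsion relations in [HW, §4].

**Proposition 8.** *There is an integer $C$ such that the following hold for all $s\ge0$ and $\mu\ge1$.*

1. *If $t\ne-r$, the map $\widetilde E^{s,t}(\mu+Cp^{v_p(t+r)})\to\widetilde E^{s,t}(\mu)$ is zero.*
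2. *The map $\widetilde E^{s,-r}(C\mu)\to\widetilde E^{s,-r}(\mu)$ is zero for $s>0$. For $s=0$ its image is spanned by the $\phi_u$.*

*Proof.* Write $\partial$ for the cosimplicial coboundary. Start with a cocycle at level $\mu+C_1q+4$, with $q$ to be chosen. By Proposition 5, its image two levels lower is $\Psi(b)$ for some $b\in B^s$ of degree $t+r$, and $\partial b\in K_{\mu+C_1q}$.

Let $\operatorname{ct}\colon T\to k$ take the coefficient of $1$ in the basis of monomials in the $\lambda_z$. If $h$ is any linear combination of the maps $\operatorname{ct}\circ h_i$, Lemma 7 gives
$$\Psi_\mu(h\partial b)=0. \tag{6}$$

*Part 1.* Take $q=p^{v_p(t+r)+1}$ and $h=\sum_i(-1)^i\operatorname{ct}\circ h_i$. The $h_i$ form the standard cosimplicial homotopy between the identity and the map $\sigma$ acting on all tensor factors. Thus
$$\partial h+h\partial=\operatorname{ct}\circ\sigma-1.$$
Write denominators as powers of $L^q$. Then $\operatorname{ct}\circ\sigma$ retains only those monomials of the numerator in which the total exponent of each variable is divisible by $q$. It therefore vanishes in degrees not divisible by $q$, and by continuity the same holds on $B^s$. So it kills $b$, and (6) shows that $\Psi_\mu b$ is a coboundary.

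*Part 2.* Take $C_0\mu\le q<pC_0\mu$. On $B^{s+1}$ put $h=(-1)^{s+1}\operatorname{ct}\circ h_s$. For $f\in R$, the element $\bar f=\operatorname{ct}\sigma(f)$ is the $q$-th power of an element of $P$. For $s>0$, direct calculation gives
$$(\partial h+h\partial-1)(f_0\otimes\dots\otimes f_s)=(f_0\otimes\dots\otimes f_{s-1}\otimes1)\,(\eta_{s-1}\bar f_s-\eta_s\bar f_s)\in J^q.$$

Every element of degree zero in the closure of $J^q$ lies in $K_\mu$. Indeed, its monomials have $\|\theta\|\ge q\geq\mu$, so $W_{\mu-\|\theta\|}\Sigma^{|\theta|}k$ is connective and has no $\pi_{-r}$. By (6), $\Psi_\mu b$ is again a coboundary.

For $s=0$ we have $Z_\mu A^0=W_\mu k$ and $h\partial b=b-\bar b$. Thus $\Psi_\mu b=\bar b\cap\phi$, which lies in the span of the $\phi_u$ by Lemma 2. Conversely, the $\phi_u$ are cocycles at every level, because they come from the sphere. ∎

*Proof of Theorem C.* Put $w=|t|+m|\gamma|$ and $\mu=m+(c+2)w+1$. Then $\pi_tW_mA^\bullet=\pi_tW_m\tau_{\le2w}A^\bullet$. By (5), for $m'\geq\mu$ the map $E_2^{s,t}(m')\to E_2^{s,t}(m)$ factors through $\widetilde E^{s,t}(m')\to\widetilde E^{s,t}(\mu)$. Apply Proposition 8, noting that $p^{v_p(t+r)}\le|t+r|$ when $t\neq -r$. The residues are independent in the limit by Lemma 2. ∎

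## 6. The upper bound in Theorem A

Let $(E_m)_{m\ge0}$ be a tower of spectra with finite homotopy groups, and let $E_\infty$ be its limit. Then $\pi_*E_\infty=\lim\pi_*E_m$. Call the tower *$i$-tame* if $\bigoplus_d\pi_dE_\infty$ is finite and there is a constant $C$ such that
$$\operatorname{im}(\pi_dE_{m'}\to\pi_dE_m)=\operatorname{im}(\pi_dE_\infty\to\pi_dE_m)$$
whenever $m'\ge CD(\log D)^i$, where $D=2+|d|+m$.

**Proposition 9.** *For $G=V$, the tower $W_mN$ is $1$-tame. The homotopy of its limit is the $k$-vector space with basis $\{\phi_u\}$, in degree $-r$.*

*Proof.* Put $w=|d|+m|\gamma|$ and $\mu_0=m+(c+2)w+1$.

The normalized part of $\pi_*A^s$ has weight at least $s$. Hence $N_w=\operatorname{Tot}\tau_{\le2w}A^\bullet$ equals $\operatorname{Tot}_w\tau_{\le2w}A^\bullet$, and the fibre of $N\to N_w$ is $(w+1)$-connective. So $\pi_dW_mN$ injects into $\pi_dW_mN_w$. By (5), a class of $\pi_dW_{m'}N$ dies in $\pi_dW_mN$ if it dies in $\pi_d\operatorname{Tot}_wZ_{\mu_0}A^\bullet$.

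Suppose the class vanishes in $\operatorname{Tot}_{s-1}Z_\mu A^\bullet$. Since it lifts to $\operatorname{Tot}_{s+1}$, its image in $\operatorname{Tot}_s$ is represented by a cocycle of bidegree $(s,d+s)$. By Proposition 8, this image vanishes after lowering $\mu$. When $(s,d)=(0,-r)$, we must first subtract a combination of the $\phi_u$.

Perform this step for $s=0,\dots,w$. At most one step has $d+s=-r$, and it multiplies the required level by a constant. Each other step adds $Cp^{v_p(d+s+r)}$ to the required level. Since
$$\sum_{0<|j|\le n}p^{v_p(j)}\le2n(1+\log_pn),$$
and $w,\mu_0=O(D)$, a starting level $m'=O(D\log D)$ suffices.

The image in $\pi_dW_mN$ is therefore zero for $d\ne-r$, and is generated by the $\phi_u$ for $d=-r$. The classes $p\phi_u$ vanish on $\operatorname{Tot}_0$ at every level, so the same argument shows that they are zero. Independence in the limit follows from Lemma 2. ∎

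**Lemma 10.** *In a cofibre sequence of towers $E'\to E\to E''$, if $E'$ is $i$-tame and $E''$ is $j$-tame, then $E$ is $(i+j)$-tame.*

*Proof.* Finiteness is clear. Given $d$ and $m$, choose $m'=O(D(\log D)^i)$ as in the tameness of $E'$, and large enough that the finite group $\pi_*E'_\infty$ injects into $\pi_*E'_{m'}$. Then choose $m''=O(D(\log D)^{i+j})$ using the tameness of $E''$ at $(d,m')$.

Let $x\in\pi_dE_{m''}$. Its image in $\pi_dE''_{m'}$ comes from some $x''\in\pi_dE''_\infty$. The boundary of $x''$ vanishes at level $m'$, so it is zero. Thus $x''$ lifts to some $x_\infty\in\pi_dE_\infty$. At level $m'$, the difference $x-x_\infty$ comes from $E'_{m'}$. At level $m$ it therefore comes from $E'_\infty$. ∎

Now let $G$ be arbitrary, and put $M_m(G)=(S^{-m\gamma}\otimes\mathbf N_G)^G$. Isotropy separation gives a finite filtration of this tower. Its layers are
$$\bigl(S^{-m\gamma^H}\otimes\Phi^H\mathbf N_G\bigr)_{h(N_G(H)/H)},$$
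one for each conjugacy class of subgroups $H$. All have finite homotopy groups. For normal $H$, we have $\Phi^H\mathbf N_G\simeq\mathbf N_{G/H}$ [BR, Proposition 2.1], and $\gamma^H$ is the reduced regular representation of $G/H$.

**Step 1: the tower $M(G)$ is $r$-tame.**

If $H$ is not normal, its normalizer fixes a nonzero vector of $\gamma$. The transition maps of that layer are then null.

Suppose $H$ is normal and $G/H$ is not elementary abelian. By Serre's theorem [Se], some product of Bocksteins of nonzero classes in $H^1(G/H;k)$ vanishes. So the Euler class of $\gamma^H$ is nilpotent. A fixed number of transitions therefore kills the tower attached to any $k[G/H]$-module. Only $O(D)$ Postnikov layers of $k^{\otimes G/H}$ affect $\pi_d$ at level $m$, so $O(D)$ transitions induce zero into that group.

These two cases cover all subgroups that do not contain the Frattini subgroup. Let $V=(C_p)^r$ be the Frattini quotient. By Lemma 10, the fibre of $M(G)\to M(V)$ is $0$-tame, with limit zero.

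Filter $M(V)$ by the order of $H$. One layer is the constant tower $k$. Each of the other $r$ layers is a finite direct sum of towers covered by Proposition 9, and so is $1$-tame. Lemma 10 shows that $M(G)$ is $r$-tame.

**Step 2: $M_\infty(G)=0$.**

By Step 1 we may assume $G=V$. We induct on $r$.

For $H\neq1$, let $\widetilde E_H$ be the pointed $V$-space whose $K$-fixed points are $S^0$ if $H\le K$, and are contractible otherwise. In $V$-spectra,
$$\widetilde EV\simeq\lim_{H\ne1}\widetilde E_H,$$
a finite limit over the poset of nontrivial subgroups. Indeed, the geometric $K$-fixed points of the right side are the $\mathbb S$-valued cochains on the poset $\{H:1\ne H\le K\}$. That poset is empty if $K=1$, and contractible otherwise.

We obtain a cofibre sequence
$$\lim_mW_mN\longrightarrow M_\infty(V)\longrightarrow\lim_{H\ne1}M_\infty(V/H),$$
where $M_\infty(1)=k$. By induction, the last diagram vanishes except at $H=V$. Its limit is thus the fibre of $k\to k^{|\mathcal B|}$, where $\mathcal B$ is the poset of proper nontrivial subgroups of $V$.

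By the Solomon–Tits theorem [So], the reduced cohomology of $\mathcal B$ has dimension $p^{\binom r2}$ and lies in degree $r-2$. This includes the empty poset when $r=1$. So the third term of the cofibre sequence has homotopy only in degree $1-r$, of dimension $p^{\binom r2}$.

By Proposition 9, the first term has homotopy only in degree $-r$, with basis $\{\phi_u\}$. By Lemma 1, these classes map to zero in $\pi_{-r}M_\infty(V)$. The connecting homomorphism is therefore onto. Its source and target have the same finite order, so it is an isomorphism. Hence $M_\infty(V)=0$.

**Step 3: general degrees.**

Steps 1 and 2 show that $\pi^G_{d+m'\gamma}\mathbf N_G\to\pi^G_{d+m\gamma}\mathbf N_G$ is zero for $m'\ge CD(\log D)^r$, where $D=2+|d|+m$.

Write $\alpha=d+\beta$ with $\beta^G=0$. Choose $m=O(1+|\alpha|)$ so that $m\gamma\pm\beta$ are actual representations. Up to a unit, multiplication by $a^j$ factors through Euler classes as
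$$\pi^G_{\alpha+j\gamma}\to\pi^G_{d+(j-m)\gamma}\to\pi^G_{d+m\gamma}\to\pi^G_\alpha.$$
After enlarging $C$, the middle map is zero in the range stated in Theorem A(1). ∎

## 7. The lower bound in Theorem A

Put $d=2p^i-1$, and let $\rho$ be the real regular representation, so that $\gamma=2(\rho-1)$. For $x\in\pi_dN$, define $\mathcal P_G(x)\in\pi_d^G\mathbf N_G$ using the multiplicative norm:
$$S^d\to S^{d\rho}=N_e^GS^d\xrightarrow{N_e^Gx}N_e^G(k^{\otimes G})\to\mathbf N_G.$$
The first map shows that $\mathcal P_G(x)$ is divisible by $a^{p^i-1}$. We must find $x$ for which it is nonzero.

For a subgroup $H$ of index $p$, we have $\Phi^H\mathcal P_G(x)=\mathcal P_{G/H}(\bar x)$, where $\bar x$ is the image of $x$ under the split surjection $k^{\otimes G}\to k^{\otimes G/H}$. So we may assume that $G=C_p$, with generator $g$.

For any $\mathbb E_\infty$-ring $E$ with $G$-action, the corresponding operation $\pi_*E\to\pi_*E^{hG}$ in positive degrees is induced by a natural pointed map $\Omega^\infty E\to\Omega^\infty E^{hG}$. It therefore commutes with the Mayer–Vietoris boundary for $E=k\times_{A^1}k$. Since $k$ and $k^{hG}$ have no positive homotopy, these boundaries are isomorphisms
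$$\pi_{d+1}A^1\cong\pi_dE,\qquad \pi_{d+1}(A^1)^{hG}\cong\pi_dE^{hG}.$$

Let $x$ be the image of the Milnor generator of degree $d$ under $k^{\otimes\{1,g\}}\to N$. By §3, the map $N\to E$ sends $x$ to a unit multiple of $v^{p^i}\in\pi_{d+1}A^1$, where $v=v_g-v_1$. It remains to show that $\mathcal P_G(v^{p^i})\ne0$.

This class lifts to the homotopy fixed points of $\tau_{\ge2w}A^1$, with $w=p^{i+1}$. Its leading term is
$$L^{p^i}\prod_{h\in G}(hv)^{p^i}\in H^*(G;\operatorname{Sym}^wI),$$
where $I=\pi_2A^1$ is the augmentation ideal of $k[G]$. The map $I\to I/I^2\cong k$ sends this term to $L^{p^i}$. So the leading term remains nonzero after inverting $L$.

Finally, the proof of (4) shows that $\pi_*(\tau_{\le2w}A^1)^{\rm loc}\to\pi_*(\tau_{\le2w-2}A^1)^{\rm loc}$ is onto. Hence the localized cohomology of $\operatorname{Sym}^wI$ injects into its source, and $\mathcal P_G(v^{p^i})\neq0$. ∎
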